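\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\O}{\mathcal O}
\newcommand{\F}{\mathbb F}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}\newcommand{\T}{\mathbb T}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cX}{\mathcal X}\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}\newcommand{\cF}{\mathcal F}\newcommand{\cB}{\mathcal B}
\newcommand{\cW}{\mathcal W}\newcommand{\g}{\mathfrak g}\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}\newcommand{\fS}{\mathfrak S}
\newcommand{\rb}{\overline\rho}\newcommand{\Nb}{\overline N}\newcommand{\Pb}{\overline\Phi}
\newcommand{\Gh}{\widehat G}\newcommand{\tp}{\mathsf T}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
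\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Cl}{Cl}\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\diag}{diag}

\title{Patching and Binomial Multiplicities for Unitary and Orthogonal Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the localized Hecke module of $\ell$-adic automorphic forms for three families of definite groups of arbitrary rank: unitary groups attached to matrix algebras over a quaternion algebra, unitary groups of even-dimensional hermitian spaces, and odd special orthogonal groups. At maximal level and under Taylor--Wiles hypotheses, this module is the image of a tensor product of exterior powers of monodromy operators, one for each finite place where the group is not quasi-split. The mod $\ell$ multiplicity of an $n$-dimensional Galois representation is therefore a product of local factors. A place where the representation is scalar contributes $\binom n{n/2}$ or $n$, according to the local group. This extends the multiplicity $2^k$ phenomenon of Ribet and Manning to all ranks, with no banality assumption. We also obtain an integral $R=\T$ theorem and compute the endomorphism ring of the Hecke module.
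\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview and statement of main result}

The Taylor--Wiles--Kisin method assembles spaces of automorphic forms into a maximal Cohen--Macaulay module $M_\infty$ over a ring $R_\infty$ built from local deformation rings. If $R_\infty$ is regular then $M_\infty$ is free, which is how Diamond \cite{Dia} and Fujiwara \cite{Fuj} proved mod $\ell$ multiplicity one. At a place where the group is not quasi-split the local ring can be singular, and multiplicity one can fail.

For quaternion algebras, Manning \cite{M1} showed that self-duality still determines $M_\infty$: it is a square root of the canonical module, and the class group has no $2$-torsion. He deduced that the multiplicity is a power of $2$. The obstacle to doing the same in higher rank is local. One has to control the class group of a deformation ring whose equations are not known, and then count the generators of a reflexive module over it. We solve this local problem, in every rank, for the groups below.

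Let $F$ be a totally real field and let $n=2t$. We consider two kinds of groups $G/F$, both compact at infinity.
\begin{itemize}
\item[(U)] $E/F$ is a CM extension unramified at all finite places, with conjugation $c$. The algebra $\cB$ is central simple of degree $n$ over $F$, is split at the finite places inert in $E$, and has a positive involution $\dagger$ of the first kind. The group $G$ is the unitary group of $(\cB\otimes E,\dagger\otimes c)$.
\item[(O)] $G$ is the special orthogonal group of a totally definite quadratic space of dimension $n+1$. We put $E=F$ and $c=1$.
\end{itemize}
Case (U) includes $\cB=M_t(D)$ with $D$ a quaternion algebra, and all totally definite hermitian spaces of dimension $n$ over $E$.

Let $\Sigma$ be the set of finite places where $G$ is not quasi-split. In case (O) we call them \emph{orthogonal}. In case (U) we call $v\in\Sigma$ \emph{hermitian} if it is inert in $E$, and \emph{quaternionic} if it splits, so that $G(F_v)=\GL_t(D_v)$ for the quaternion division algebra $D_v$. Put $t_v=t$ at quaternionic places and $t_v=1$ at the others, and let $q_v$ be the norm of $v$.

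The level $K$ is maximal at every place and involves a sign $\eta_v$ at each orthogonal place (see Section \ref{ss:not}). The associated Galois representations $\rho$ of $G_E$ have dimension $n$. For $v\in\Sigma$ we choose a place of $E$ above $v$, and write $\Phi_v$ for the image under $\rho$ of an arithmetic Frobenius and $1+N_v$ for the image of a generator of tame inertia. Put $\lambda_v=q_v^2$ at hermitian places and $\lambda_v=\eta_vq_v$ at orthogonal places. Let $\Gh$ be $\GL_n$ in case (U) and $\mathrm{Sp}_n$ in case (O), with Lie algebra $\g$ over the residue field $\F$.

\begin{thm}\label{main}
Let $\rb:G_E\to\GL_n(\F)$ be a representation in characteristic $\ell$. Assume:
\begin{enumerate}
\item $\rb$ is automorphic for $G$, of level $K$ and weight $\xi$.
\item $\ell>2n+2$ is unramified in $F$. The places above $\ell$ are not in $\Sigma$, and in case (U) they split in $E$. At each embedding, the Hodge--Tate weights attached to $\xi$ differ by less than $\ell/2-1$.
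\item In case (U), $q_v^j\not\equiv-1\pmod\ell$ for $v\in\Sigma$ and $1\le j\le t_v$.
\item The group $\Gamma=\rb(G_{E(\zeta_\ell)})$ is absolutely irreducible, and every simple $\Gamma$-submodule of $\g$ has a nonzero vector fixed by an element of $\Gamma$ with distinct eigenvalues.
\end{enumerate}
Let $M$ be the module of automorphic forms localized at $\rb$, let $\T$ be its Hecke algebra, and let $N_v\in M_n(\T)$ be the monodromy operators of the Galois representation over $\T$. Then $M$ is isomorphic to the $\T$-module spanned by the rows of the matrix
\[\bigotimes_{v\in\Sigma}\wedge^{t_v}N_v.\]
The multiplicity of $\rb$ is $\prod_{v\in\Sigma}m_v$, where $m_v$ depends only on the type of $v$, the sign $\eta_v$ if there is one, and the restriction of $\rb$ to $v$. These factors are as follows.
\begin{itemize}
\item[(a)] At a hermitian or orthogonal place, $m_v=\dim\ker(\Pb_v-\lambda_v)$ if $\Nb_v=0$, and $m_v=1$ otherwise.
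\item[(b)] At a quaternionic place, the characteristic polynomial of $\Pb_v$ on $\ker\Nb_v/\im\Nb_v$ is $\prod_i(X-a_i)(X-q_va_i)$ for a unique multiset $\{a_i\}$. Let $d_\alpha$ be the multiplicity of the root $\alpha$, and let $r_\alpha=\#\{i:q_va_i=\alpha\}$. Then
\[m_v\le\prod_\alpha\binom{d_\alpha}{r_\alpha},\]
with equality if $\Pb_v$ is semisimple on $\ker\Nb_v/\im\Nb_v$.
\end{itemize}
\end{thm}

For example, suppose that $\Sigma$ consists of $k$ quaternionic places and $k'$ others, and that $\rb$ is scalar at all of them. Then the multiplicity is
\[\binom n{n/2}^{k}\,n^{k'}.\]
In every case $m_v$ is the minimal number of generators of an explicit module $A_v$, defined in Section \ref{ss:local}.

\subsection{Earlier work on higher multiplicities}

Ribet \cite{Rib} discovered multiplicity $2$ for quaternion algebras over $\Q$. Yang, Helm and Cheng--Fu obtained bounds and further cases by geometric methods; see \cite[\S1.2]{M1}. Manning \cite{M1} proved the multiplicity $2^k$ theorem at minimal level over totally real fields.

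The closest work to ours is his sequel \cite{M2}. It treats unitary groups attached to $M_2(D)$ when $D$ ramifies only at banal primes, and the multiplicity is again a power of $2$. For $n=4$, Theorem \ref{main}(b) also covers $q_v\equiv1\pmod\ell$, where a single place can contribute $4$ or $6$.

At hermitian places, Liu, Tian, Xiao, Zhang and Zhu \cite{LTXZZ} prove $R=\T$ and freeness theorems under a rigidity hypothesis, which requires $\ell\nmid q_v^2-1$ and a simple eigenvalue. Wang \cite{Wan} and Peng--Whitmore \cite{PW} have analogous results for orthogonal groups, also under rigidity. Theorem \ref{main}(a) describes what happens when the eigenvalue is repeated.

Zhu \cite{Zhu} conjectures that automorphic forms on an inner form are governed by local coherent sheaves on which the center of the dual group acts by the Kottwitz invariant. Our modules $A_v$ are generated by the minuscule representation $\wedge^{t_v}$, in agreement with that picture. We do not compare them with Zhu's sheaves.

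\subsection{Overview of the method}

The global strategy is Manning's: we show that $M_\infty$ is self-dual of generic rank one and that only one such module exists. The local arguments are new, and use no presentation of the deformation ring.

We modify the local deformation space by adjoining a subspace $W$ of dimension $t_v$ containing the image of $N$. The modification is small and its canonical bundle is $(\det W)^{-2}$. So the sections of $(\det W)^{-1}$ form a self-dual module. For uniqueness, we regard a $2$-torsion divisor class as a double cover of the smooth locus, and trivialize it by purity and proper base change. This replaces both the toric calculation and the comparison with the completion in \cite{M1}.

The main difficulty is to prove that the self-dual module is generated by the Pl\"ucker coordinates of $W$ at a quaternionic place. We expand a section along the locus where Frobenius and monodromy are both diagonal. Its leading coefficient extends to a subvariety of the Grothendieck--Springer space, and a Frobenius splitting shows that it is also the leading coefficient of a polynomial in Pl\"ucker coordinates and matrix entries. The idea of taking leading terms comes from the theory of spherical varieties \cite{Pop,Kn}.

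\subsection{The conditions in Theorem \ref{main}}

Condition (2) is a Fontaine--Laffaille hypothesis; the bound on the weights is automatic when $\xi$ is trivial. Condition (3) extends the assumption $q_v\not\equiv-1$ of \cite{M1}. Condition (4) provides Taylor--Wiles primes, and holds if $\Gamma$ contains $\mathrm{SL}_n(\F_\ell)$ in case (U) or $\mathrm{Sp}_n(\F_\ell)$ in case (O).

We treat only definite groups and representations unramified outside $\Sigma$ and $\ell$. So for $n=2$ our theorem is narrower than that of \cite{M1}. We do not treat even orthogonal groups or division algebras of higher index, and we have no closed formula in (b) when Frobenius is not semisimple.

We use the endoscopic classification \cite{Art,Mok,KMSW,Ish}. The statements on which it was conditional are proved in the preprints \cite{AGIKMS,HD}.

\subsection{Definitions and notation}\label{ss:not}

Let $\O$ be the ring of integers of a sufficiently large finite extension of $\Q_\ell$, with uniformizer $\varpi$ and residue field $\F$. Let $\varepsilon$ be the cyclotomic character, and let $S$ be the union of $\Sigma$ and the places above $\ell$.

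The level $K=\prod K_v$ is hyperspecial outside $\Sigma$ and special maximal compact at $\Sigma$. At an orthogonal place we take the special subgroup of larger volume. It is the stabilizer of a maximal lattice, once the form is scaled so that its anisotropic kernel is a uniformizer times the reduced norm on the trace zero quaternions. There we also choose $\eta_v=\pm1$, and let $\delta_v(g)$ be $\eta_v$ raised to the valuation of the spinor norm of $g$.

The weight $\xi$ is an irreducible algebraic representation of $\mathrm{Res}_{F/\Q}G$. Let $\cW$ be its Weyl module over $\O$, on which $K$ acts through the places above $\ell$, twisted by the characters $\delta_v$. For an open subgroup $K'\subseteq K$ put
\[\mathcal S(K')=\{f:G(F)\backslash G(\A_{F,f})\to\cW\mid f(gk)=k^{-1}f(g)\text{ for }k\in K'\}.\]
Our Hecke algebras are generated by the coefficients of the Hecke polynomials at the places outside $S$ where $K'_v=K_v$, using only split places in case (U). We normalize them so that the associated Galois representations satisfy $\rho^c\cong\rho^\vee\otimes\varepsilon$.

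Condition (1) says that $\rb$ corresponds to a maximal ideal $\m$ in the support of $\mathcal S(K)$. We set $M=\mathcal S(K)_\m$, and let $\T$ be the image of the Hecke algebra in $\End(M)$. The \emph{multiplicity} of $\rb$ is $\dim_\F(M/\varpi)[\m]$. It equals $\dim_\F M/\m M$, because $M$ is self-dual (Lemma \ref{dual}).

\subsection{Endomorphisms of Hecke modules}

Our second result is the analogue in all ranks of \cite[Theorem 1.2]{M1}. Let $R$ be the global deformation ring of Section \ref{ss:global}.

\begin{thm}\label{RT}
Under the hypotheses of Theorem \ref{main}, the maps $R\to\T$ and $\T\to\End_\T(M)$ are isomorphisms, and there is a surjection $M\otimes_\T M\to\Hom_\O(\T,\O)$. The ring $\T$ is Gorenstein if and only if $\rb$ has multiplicity one.
\end{thm}

See \cite{BKM} for the use of such statements in comparing congruence ideals.

\section{Galois Deformation Rings}

In case (O) let $\cG=\mathrm{GSp}_n$. In case (U) let $\cG=(\GL_n\times\GL_1)\rtimes\{1,\jmath\}$ be the group of \cite[\S2.1]{CHT}, in which $\jmath(g,a)\jmath^{-1}=(ag^{-\tp},a)$, the multiplier of $(g,a)$ is $a$, and that of $\jmath$ is $-1$. The representation $\rb$ comes from a homomorphism $\bar r:G_F\to\cG(\F)$. All its lifts are taken with multiplier $\varepsilon$.

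\subsection{Local deformation rings}\label{ss:local}

For $v\mid\ell$ let $R_v$ be the framed Fontaine--Laffaille deformation ring. It is formally smooth over $\O$ of relative dimension $\dim\Gh+[F_v:\Q_\ell]e$, where $e$ is the number of positive roots of $\Gh$ \cite[\S2.4.1]{CHT}, \cite{Boo}.

Now fix $v\in\Sigma$, and write $q=q_v$, $\lambda=\lambda_v$ and $\Lambda=\O^n$. We define $\O$-schemes $\cF$ and $\cZ$, where $\cF$ parametrizes the images of Frobenius.

\emph{Quaternionic places.} Let $\cF=\GL_n$. Let $\cZ^\flat$ be the scheme of triples $(W,\Phi,N)$ in which $W\subset\Lambda$ is a subbundle of rank $t$, the element $\Phi\in\cF$ preserves $W$, and $N:\Lambda/W\to W$ satisfies $\Phi N=qN\Phi$. The open subscheme $\cZ^\circ$ on which $N:\Lambda/W\to W$ is invertible is smooth and irreducible, of relative dimension $n^2$. Let $\cZ$ be its closure.

\emph{Orthogonal places.} Let $\cF$ be the scheme of $\Phi\in\mathrm{GSp}_n$ with multiplier $q$. For $x\in\Lambda$ put $\beta(x)=\langle x,\cdot\rangle\in\Lambda^\vee$.

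\emph{Hermitian places.} Let $\cF$ be the scheme of elements $(b,-q)\jmath$ with $b\in\GL_n$. The square of such an element has first component $\Phi=-qbb^{-\tp}$. Put $\beta(x)=(b^{-1}x)^\tp$.

In the last two cases, a point of $\cZ$ consists of a point of $\cF$, a line subbundle $W\subset\Lambda$ on which $\Phi=\lambda$, and an element $N\in W\otimes\beta(W)\subset M_n$. Let $\cZ^\circ$ be the locus where $N\ne0$.

In the hermitian case, the relation between Frobenius and tame inertia reads $bN^\tp=-qNb$. Over a field, a nonzero matrix $N=xy^\tp$ satisfies it exactly when $by=-qb^\tp y$ and this vector is proportional to $x$. The equation $by=-qb^\tp y$ is equivalent to $\Phi(by)=q^2by$. Thus $\cZ^\circ$ consists of all solutions with $N$ of rank one. The same equation gives $(1+q)y^\tp by=0$, so $N^2=0$ on $\cZ$.

In all three cases let $\cX\subset\cF\times M_n$ be the scheme-theoretic image of $\cZ$. The map $\cZ\to\cX$ is projective. It is an open immersion on $\cZ^\circ$, where $W=\im N$. By Lemma \ref{points} below, $\bar r|_{G_{F_v}}$ gives an $\F$-point of $\cX$. Let $R_v$ be the completed local ring there. Sending a generator of tame inertia to $1+N$ makes $R_v$ a conjugation-invariant quotient of the framed deformation ring, of relative dimension $\dim\Gh$. We define
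\[A_v=\text{the $R_v$-module spanned by the rows of }\wedge^{t_v}N,\qquad m_v=\dim_\F A_v\otimes_{R_v}\F.\]

\subsection{Global deformation rings}\label{ss:global}

For a finite set $Q$ of places outside $S$, let $R_Q$ classify the deformations of $\bar r$ that are unramified outside $S\cup Q$ and are of type $R_v$ at each $v\in S$. Put $R=R_\varnothing$. Adding frames at $S$ gives a power series ring $R_Q^\square$ over $R_Q$ in $|S|\dim\Gh$ variables. It is an algebra over $R_{\rm loc}=\widehat\bigotimes_{v\in S}R_v$.

We need the following known facts about automorphic representations.

\begin{prop}\label{aut}
Let $K'\subseteq K$ agree with $K$ at $S$, and let $\pi$ contribute to $\mathcal S(K')_\m$. Then $\pi$ is tempered and has automorphic multiplicity one. There is an odd lift $r_\pi$ of $\bar r$, crystalline above $\ell$ with the weights attached to $\xi$. At finite places prime to $\ell$, the Frobenius-semisimplified Weil--Deligne representation of $r_\pi|_{G_E}$ is the suitably normalized Langlands parameter of $\pi$. The representation $r_\pi|_{G_E}$ determines all the local $L$-packets of $\pi$.
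\end{prop}

\begin{proof}
The representation $\pi$ has an Arthur parameter $\Pi$ on $\GL_n/E$ \cite[Ch.~3]{KMSW}, \cite{Ish}. It is cuspidal, since otherwise $\rb$ would be reducible. It is also regular algebraic and polarized. Its Galois representation, with the stated sign and local properties, is given by \cite[Theorem 2.1.1]{BLGGT} and \cite{Car}, and $\Pi$ is tempered by \cite{Car}.

It remains to see that $\pi_v$ lies in the packet of $\Pi_v$ for all $v$, and that $\pi$ has multiplicity one. In case (O) this is the multiplicity formula of \cite{Ish}. In case (U) the general formula of \cite{KMSW} is proved only for hermitian spaces, but the case of cuspidal $\Pi$ holds for every inner form, as follows. Such a parameter comes from no proper Levi subgroup and no proper endoscopic group. So the stabilization of the $\Pi$-part of the trace formula \cite[Ch.~3]{KMSW} and the stable multiplicity formula \cite{Mok} give
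\[\sum_\pi m(\pi)\operatorname{tr}\pi(f)=\prod_vf_v^*(\Pi_v).\]
Here $\pi$ runs over the representations with parameter $\Pi$, and $f_v^*(\Pi_v)$ is the stable character of the transfer of $f_v$. Each factor is the Kottwitz sign times the sum of the characters in the tempered packet of $G(F_v)$, by \cite[Theorem 1.6.1]{KMSW} and, at quaternionic places, \cite{DKV}. The signs have product $1$, and linear independence of characters finishes the proof.
\end{proof}

\begin{lemma}\label{points}
For $\pi$ as above and $v\in\Sigma$, the representation $r_\pi|_{G_{F_v}}$ is given by a point of $\cZ^\circ$. The module $M[1/\ell]$ is free of rank one over $\T[1/\ell]$.
\end{lemma}

\begin{proof}
After twisting by $\delta_v$ at an orthogonal place, $\pi_v$ is $K_v$-spherical. So it is the spherical constituent of a representation induced from an unramified character $\chi$ of a minimal parabolic subgroup, and its spherical vector is unique up to scalars. Since $K_v$ has the largest volume among special subgroups, we are in the standard case of \cite[Ch.~V]{Mac}, and temperedness forces $\chi$ to be unitary.

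Tempered parameters are compatible with parabolic induction. Hence the parameter of $\pi_v$ is $\bigoplus_{i=1}^t\chi_i\otimes\mathrm{St}_2$ at a quaternionic place, and $\mathrm{St}_2\oplus\bigoplus_{i=1}^{t-1}(\chi_i\oplus\chi_i^{-1})$ at the others. At an orthogonal place it is twisted by the unramified character with value $\eta_v$. So inertia acts unipotently, $N^2=0$, and $N$ has rank $t_v$. At an orthogonal place $\Phi$ acts on $\im N$ by $\eta_vq$. This proves the first claim.

The parameter determines $\chi$ up to the Weyl group, and so determines $\pi_v$. At level $K$ the same holds at every finite place. Thus each eigensystem in $M[1/\ell]$ comes from a single $\pi$, and occurs once.
\end{proof}

\subsection{Two lemmas about deformation rings}

\begin{lemma}\label{RtoT}
If $K'$ agrees with $K$ outside $Q$, then $R_Q$ surjects onto the Hecke algebra of $\mathcal S(K')_\m$.
\end{lemma}

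\begin{proof}
This Hecke algebra is reduced, $\O$-flat and generated by traces. By Carayol's lemma the $r_\pi|_{G_E}$ descend to it, and by Schur's lemma so does their pairing; compare \cite[Proposition 3.4.4]{CHT}. The local conditions can be checked at each $\pi$, where they follow from Proposition \ref{aut} and Lemma \ref{points}.
\end{proof}

Let $d_0$ be the rank of $\Gh$.

\begin{lemma}\label{TW}
For $r$ large and every $i\ge1$ there is a set $Q_i$ of $r$ places outside $S$ with the following properties. Each $v\in Q_i$ splits completely in $E(\zeta_{\ell^i})$, and $\rb(\mathrm{Frob}_v)$ has distinct eigenvalues. The ring $R_{Q_i}^\square$ is a quotient of
\[R_\infty=R_{\rm loc}[[X_1,\dots,X_g]],\qquad g=d_0r-[F:\Q]e.\]
\end{lemma}

\begin{proof}
Let $F_i$ be the field cut out by $\bar r$ and $\zeta_{\ell^i}$. Since $\ell>2n+2$, we have $H^1(\Gamma,\F)=H^1(\Gamma,\g)=0$ by \cite{GHTT}. Also $H^0(G_F,\g)=H^0(G_F,\g(1))=0$. Inflation-restriction now gives $H^1(F_i/F,\g(1))=0$.

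So a nonzero class $\kappa\in H^1(G_{F,S},\g(1))$ has nonzero restriction to $G_{F_i}$, and its values there span a nonzero submodule of $\g$. By (4) there is $\gamma\in G_{E(\zeta_{\ell^i})}$, with distinct eigenvalues, such that this submodule is not contained in $(\gamma-1)\g$. Multiplying $\gamma$ by an element of $G_{F_i}$, we may assume $\kappa(\gamma)\notin(\gamma-1)\g$. By Chebotarev we can therefore choose $Q_i$ so that $H^1(G_{F,S},\g(1))$ injects into $\bigoplus_{v\in Q_i}H^1(F_v,\g(1))$.

The Greenberg--Wiles formula then shows that the relative tangent space has dimension $\sum_{v\in Q_i}h^2(F_v,\g)-\sum_{v\mid\infty}h^0(F_v,\g)$. This equals $g$ because $\bar r$ is odd.
\end{proof}

Thus $\dim R_\infty=1+|S|\dim\Gh+d_0r$.

\section{Class Groups of Local Deformation Rings}

Let $A_\infty$ be the tensor product over $R_\infty$ of the modules $A_v\otimes_{R_v}R_\infty$, for $v\in\Sigma$. This section proves the following theorem, and then computes the numbers $m_v$.

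\begin{thm}\label{selfdual}
The ring $R_\infty$ is a normal Cohen--Macaulay domain. Every reflexive module $M_\infty$ of generic rank one with $M_\infty\cong\Hom(M_\infty,\omega_{R_\infty})$ is isomorphic to $A_\infty$. There is a surjection $A_\infty\otimes A_\infty\to\omega_{R_\infty}$.
\end{thm}

We first work at one place $v\in\Sigma$. Let $\cL=(\det W)^{-1}$, a line bundle on $\cZ$ that is ample over $\cX$. We call a birational morphism \emph{small} if it contracts no divisor.

\begin{prop}\label{local}
\begin{enumerate}
\item[(a)] The special fiber of $\cZ$ is generically smooth, $\cZ\to\cX$ is small, and $\omega_\cZ\cong\cL^2$ away from codimension two.
\item[(b)] For all $m\ge0$ the map $\Sym^m(\wedge^{t_v}\Lambda^\vee)\otimes\O[\cX]\to H^0(\cZ,\cL^m)$ is surjective. The schemes $\cZ$ and $\cX$ are normal.
\item[(c)] $\cX$ is Cohen--Macaulay.
\end{enumerate}
\end{prop}

We shall twice use Kempf's criterion, a consequence of Grothendieck duality. Suppose that $\mathcal T$ is smooth over $\O$, that it is proper and birational over $\Spec H^0(\mathcal T,\O_{\mathcal T})$, and that $\O_{\mathcal T}$ and $\omega_{\mathcal T}$ have no higher cohomology. Then $H^0(\mathcal T,\O_{\mathcal T})$ is Cohen--Macaulay.

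\subsection{Monodromy of rank one}

\begin{proof}[Proof of Proposition \ref{local} at hermitian and orthogonal places]
Let $\cZ_0\subset\cF\times\mathbb P^{n-1}$ be defined by $(\Phi-\lambda)x=0$. Then $\cZ$ is the total space of $\O(-2)$ over $\cZ_0$.

For fixed $x\ne0$ these $n$ equations cut out a smooth connected subscheme of $\cF$ of codimension $n$. In the orthogonal case this holds because $\mathrm{Sp}_n$ is transitive on nonzero vectors, with smooth connected stabilizers. In the hermitian case we use $y=b^{-1}x$ as the coordinate instead. The equation becomes $(b+qb^\tp)y=0$, and the linear map $b\mapsto(b+qb^\tp)y$ is surjective already on symmetric matrices, since $1+q$ is a unit. So $\cZ_0$ and $\cZ$ are smooth and irreducible.

By adjunction $\omega_{\cZ_0}$ is trivial, and hence $\omega_\cZ=\cL^2$. The only divisor outside $\cZ^\circ$ is $\cZ_0$. At its generic point $\ker(\Phi-\lambda)$ is a line, so it is not contracted. This proves (a).

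The Koszul resolution of $\O_{\cZ_0}$ has the term $\wedge^i\Lambda^\vee(-i)$ in degree $i\le n$. For $a\ge0$ we have $H^j(\mathbb P^{n-1},\O(a-i))=0$ whenever $j\ge\max(i,1)$. So $\O_{\cZ_0}(a)$ has no higher cohomology, and its sections are generated over $\O[\cF]$ by $\Sym^a\Lambda^\vee$. Now
\[H^j(\cZ,\cL^m)=\bigoplus_{k\ge0}H^j(\cZ_0,\O(m+2k)),\]
and the entries of $N$ span $\Sym^2\Lambda^\vee$ over $\O[\cF]$. This gives the surjectivity in (b). The case $m=0$ shows that $\cX$ is normal, and Kempf's criterion gives (c).
\end{proof}

\subsection{The quaternionic model}\label{ss:model}

Until the end of Section \ref{ss:lead}, $v$ is quaternionic. For $s\ge0$ let $C_s\subset M_s^3$ be the closure of
\[\{(g_1,g_2,N):N\text{ invertible},\ g_1N=qNg_2\}.\]
It maps to the scheme $\Xi_s$ of pairs $(g_1,g_2)$ such that $g_1$ and $qg_2$ have the same characteristic polynomial.

The characteristic polynomial map $M_s\to\A^s$ is flat with irreducible fibers, and is smooth at cyclic matrices. The non-cyclic matrices have codimension at least $2$ in every fiber. Hence $\Xi_s$ is an integral complete intersection, flat over $\O$ and smooth away from codimension $4$. The open set $\Xi_s^{\rm cyc}$ where both matrices are cyclic has complement of codimension at least $2$.

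Over $\Xi_s^{\rm cyc}$ the solutions $N$ form a vector bundle of rank $s$, in which the invertible solutions are dense. This bundle is therefore the preimage of $\Xi_s^{\rm cyc}$ in $C_s$. It follows that the locus $N=0$ in $C_s$ is all of $\Xi_s$. It has codimension $s$ in each fiber over $\Spec\O$.

\begin{lemma}\label{slice}
A point of $\cZ^\flat$ at which $N$ has rank $t-s$ lies in $\cZ$ if and only if $(\Phi|_{W/\im N},\Phi|_{\ker N/W})\in\Xi_s$. In that case it has a neighborhood in $\cZ$ with a smooth map to $C_s$ that sends it into the locus $N=0$.
\end{lemma}

\begin{proof}
Locally there are bases of $W$ and $\Lambda/W$, depending algebraically on $(W,N)$, in which $N=\diag(1_{t-s},N')$. Let $a$ and $b$ be the matrices of $\Phi$ on $W$ and $\Lambda/W$. In blocks, $aN=qNb$ becomes
\[a_{11}=qb_{11},\quad qb_{12}=a_{12}N',\quad a_{21}=qN'b_{21},\quad a_{22}N'=qN'b_{22}.\]
The first three equations eliminate $a_{11}$, $b_{12}$ and $a_{21}$. So $(a_{22},b_{22},N')$ defines a smooth map from $\cZ^\flat$ to the scheme defined by the last equation. Smooth pullback commutes with closure.
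\end{proof}

\begin{proof}[Proof of Proposition \ref{local}(a)]
By the lemma, the locus where $N$ has rank $t-s$ has codimension $s$ in each fiber of $\cZ$. So $\cZ^\circ$ is dense in the special fiber. A divisor outside $\cZ^\circ$ has its generic point in characteristic zero, with $N$ of rank $t-1$. There the eigenvalues of $b$ are unconstrained, so $\Phi$ has distinct eigenvalues and only finitely many stable subspaces. Hence $\cZ\to\cX$ is small.

Let $\mathcal N=\Hom(\Lambda/W,W)$, the cotangent bundle of the Grassmannian. The space of triples $(W,\Phi,N)$, without the equation $\Phi N=qN\Phi$, has canonical bundle $(\det\mathcal N)^{-1}$, and $\cZ^\flat$ is cut out in it by a section of $\mathcal N$. Near rank $t-1$, the scheme $\cZ^\flat$ is smooth over the nodal hypersurface $N'(a_{22}-qb_{22})=0$. So in rank at least $t-1$ its canonical bundle is trivial, and $\cZ$ meets the other branch transversally along $\det N=0$. As $\det N$ is a section of $\cL^{-2}$, adjunction gives $\omega_\cZ=\cL^2$.
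\end{proof}

\subsection{Sections on the Grothendieck--Springer space}

Write $H=\GL_n$, and let $B=TU$ be its upper triangular Borel subgroup. For a character $\mu$ of $T$, let $L_\mu$ be the line bundle on $H/B$ whose sections satisfy $f(hb)=\mu(b)f(h)$. For a parabolic $P\supseteq B$ put
\[Y_P=\{(hP,\Phi)\in H/P\times H:\Phi\in hPh^{-1}\}.\]
The next lemma is essentially known; compare \cite{Bro,Tho}. We give a proof using a variant of the splitting of Mehta and van der Kallen \cite{MvdK}.

\begin{lemma}\label{split}
If $L$ is ample on $H/P$, then $H^i(Y_P,L)=0$ for $i>0$, and $H^0(H/P,L)\otimes\O[H]\to H^0(Y_P,L)$ is surjective.
\end{lemma}

\begin{proof}
Everything is defined and flat over $\Z$, so it suffices to work over an algebraically closed field of characteristic $p>0$. By \cite[Lemma 1.1.8 and Theorem 1.2.8]{BK} it is enough to find a Frobenius splitting of $H/B\times M_n=H\times^BM_n$ compatible with $H\times^B\mathfrak b$.

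Let $\partial_j$ and $\Delta_j$ be the lower left and upper left $j\times j$ minors, and put
\[\sigma(h,X)=\prod_{j=1}^{n-1}\partial_j(X)\prod_{j=1}^n\Delta_j(hXh^{-1}).\]
This is a section of the anticanonical bundle, of degree $n^2$ in $X$. The Frobenius-linear map defined by $\sigma^{p-1}$ therefore sends $1$ to a constant, and we must show that this constant is nonzero.

Use the chart $h=y^{-1}$ with $y$ lower unitriangular, where $\Delta_j(hXh^{-1})=\Delta_j(Xy)$. We repeatedly divide $\sigma$ by coordinates and then set those coordinates to zero.
\begin{itemize}
\item Once the $j-1$ lowest diagonals of $X$ vanish, $\partial_j(X)$ is the product of the entries on the next diagonal. This uses up the entries below the main diagonal.
\item Then $\Delta_n$ is the product of the diagonal entries.
\item For $j=n-1,\dots,1$ in turn, $\Delta_j(Xy)$ becomes $\partial_j(y)\prod_iX_{i,i+n-j}$.
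\item The remaining factor $\prod_j\partial_j(y)$ uses up the entries of $y$, as in the first step.
\end{itemize}
Every coordinate occurs exactly once. So the $(p-1)$st power of their product has coefficient $\pm1$ in $\sigma^{p-1}$, and we obtain a splitting \cite[\S1.3]{BK}.

It is compatible with the divisors $\partial_j(X)=0$, and hence with everything obtained from them by taking intersections and irreducible components. Let $E_j$ be the subbundle on which the $j$ lowest diagonals vanish. Then $E_j$ is the intersection of the components of $E_{j-1}\cap\{\partial_j=0\}$, and $E_{n-1}=H\times^B\mathfrak b$.
\end{proof}

Label the standard basis of $\Lambda$ in the order $e_1,\dots,e_t,f_t,\dots,f_1$. The group $\fS_t$ permutes the $e_i$ and the $f_i$ simultaneously. Put
\[\Theta=\{\diag(qa_1,\dots,qa_t,a_t,\dots,a_1)\}\subset T,\qquad Y=H\times^B\Theta U.\]
A generic element of $\Theta$ has distinct eigenvalues, so $H\times\Theta\to Y$ is dominant. We may therefore view sections of $L_\mu$ on $Y$ as functions on $H\times\Theta$.

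Fix $m\ge0$. For a partition $k=(k_1\ge\dots\ge k_t\ge0)$, let $\fS_k\subseteq\fS_t$ be its stabilizer, and put
\[\mu(k)=(k_1+m,\dots,k_t+m,-k_t,\dots,-k_1),\qquad V_k=H^0(Y,L_{\mu(k)}).\]

\begin{lemma}\label{inv}
The formula $(wf)(h,z)=\sgn(w)^mf(hw,w^{-1}zw)$ defines an action of $\fS_k$ on $V_k$. The invariants are the image of $H^0(H/B,L_{\mu(k)})\otimes\O[H]$, and they generate $V_k$ over $\O[\Theta]$.
\end{lemma}

\begin{proof}
Let $P$ be the parabolic such that $L=L_{\mu(k)}$ is ample on $H/P$, and let $W_P$ be the Weyl group of its Levi subgroup. The map $Y_P\to T/W_P$ is flat with geometrically normal fibers, by the facts about characteristic polynomials recalled above. So $Y_P\times_{T/W_P}\Theta$ is normal. The map to it from $Y$ is proper, and is an isomorphism over the dense locus with distinct eigenvalues. Using the vanishing in Lemma \ref{split} to change base, we get
\[V_k=H^0(Y_P,L)\otimes_{\O[T]^{W_P}}\O[\Theta].\]
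For $w\in\fS_k\subset P$ we have $\mu(k)(w)=\sgn(w)^m$. So the stated formula is the action on the factor $\O[\Theta]$. Since $\ell>t$, the invariants are obtained by replacing that factor with $\O[\Theta]^{\fS_k}$.

By Lemma \ref{split} it remains to show that $\O[T]^{W_P}\to\O[\Theta]^{\fS_k}$ is surjective. Consider a maximal set of indices $i$ with the same value $k_i$. If $k_i+m>0$, the corresponding $f_i$ form a block of $P$, which supplies all symmetric functions of these $a_i$. If $k_i=m=0$, the corresponding $e_i$ and $f_i$ form a single block. Its power sums are $(1+q^j)\sum a_i^j$, and $1+q^j$ is a unit for $j\le t$ by condition (3). Newton's identities, together with the inverse determinant of the block, again give all symmetric functions.
\end{proof}

\subsection{Leading terms}\label{ss:lead}

Let $\widetilde\cZ$ be the normalization of $\cZ$. Let $W_0=\langle e_1,\dots,e_t\rangle$, and for $x\in\A^t$ define $N_x$ by $f_i\mapsto x_ie_i$ and $e_i\mapsto0$. The morphism
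\[H\times\Theta\times\A^t\to\cZ,\qquad(h,z,x)\mapsto h\cdot(W_0,z,N_x)\]
is dominant, and so lifts to $\widetilde\cZ$. Trivializing $\det W$ by $h(e_1\wedge\dots\wedge e_t)$, we expand a section $s\in H^0(\widetilde\cZ,\cL^m)$ as
\[s=\sum_{k\in\Z_{\ge0}^t}s_k(h,z)\,x^k.\]
For $\tau\in T$ and $w\in\fS_t$ we have
\begin{equation}\label{symm}
s_k(h\tau,z)=\mu(k)(\tau)s_k(h,z),\qquad s_k(hw,z)=\sgn(w)^ms_{wk}(h,wzw^{-1}).
\end{equation}
Scaling $N$ grades the sections by $|k|=\sum k_i$. If $s\ne0$ is homogeneous, its \emph{leading exponent} is the smallest $k$ with $s_k\ne0$, where we compare $k_t$ first, then $k_{t-1}$, and so on. By \eqref{symm}, the leading exponent is a partition.

\begin{lemma}\label{extend}
If $k$ is the leading exponent of $s$, then $s_k\in V_k^{\fS_k}$.
\end{lemma}

\begin{proof}
By \eqref{symm} we need only show that $s_k$ extends to $Y$. Choose integers $0<c_1\ll\dots\ll c_t$ such that $k$ is the unique exponent of $s$ minimizing $c\cdot k$. Put $x=\diag(\epsilon^{c_1},\dots,\epsilon^{c_t})$, for a variable $\epsilon$.

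We write block matrices in the basis $e_1,\dots,e_t,f_1,\dots,f_t$. An element $g\in\Theta U$ then has the form
\[g=\begin{pmatrix}qa+a_+&b\\0&a+a_-\end{pmatrix},\]
where $a$ is diagonal, $a_+$ is strictly upper triangular and $a_-$ is strictly lower triangular. Define
\[\Phi_\epsilon=\begin{pmatrix}qa+a_++qxa_-x^{-1}&b\\0&a+a_-+q^{-1}x^{-1}a_+x\end{pmatrix}.\]
Its entries are polynomials in $\epsilon$. We have $\Phi_0=g$ and $\Phi_\epsilon N_x=qN_x\Phi_\epsilon$. So $(h,g,\epsilon)\mapsto h\cdot(W_0,\Phi_\epsilon,N_x)$ is a morphism $\gamma$ to $\cZ$, defined near $\epsilon=0$ in $H\times\Theta U\times\A^1$. It is dominant, because $T$ acts transitively on the invertible $x$. Hence it lifts to $\widetilde\cZ$, and $\gamma^*s$ is a power series in $\epsilon$ whose coefficients are regular on $H\times\Theta U$.

We compute its first term at a characteristic zero point $g=uzu^{-1}$, where $u\in U$ and $z\in\Theta$ has distinct eigenvalues. Lifting eigenvectors gives $\Phi_\epsilon=u_\epsilon z_\epsilon u_\epsilon^{-1}$, with power series $u_\epsilon\equiv u$ and $z_\epsilon\equiv z$ modulo $\epsilon$. Here $u_\epsilon$ preserves $W_0$. The diagonal matrix $z_\epsilon$ lies in $\Theta$, since $x$ is invertible for $\epsilon\ne0$. As the eigenvalues are distinct, $u_\epsilon^{-1}N_xu_\epsilon=N_{x'}$ for a diagonal $x'$.

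Let $u'$ and $u''$ be the diagonal blocks of $u_\epsilon$. Then $u'x'=xu''$, so $x_i'=x_iu''_{ii}/u'_{ii}=\epsilon^{c_i}(1+O(\epsilon))$. Therefore
\[\gamma^*s=(\det u')^{-m}\sum_js_j(hu_\epsilon,z_\epsilon)(x')^j=\epsilon^{c\cdot k}\bigl(s_k(hu,z)+O(\epsilon)\bigr).\]
The coefficient of $\epsilon^{c\cdot k}$ is thus a regular function on $H\times\Theta U$ which equals $s_k(hu,z)$ at $(h,uzu^{-1})$ on a dense set. By \eqref{symm} it is a section of $L_{\mu(k)}$ on $Y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}(b)]
Call a section of $\cL^m$ \emph{polynomial} if it comes from $\Sym^m(\wedge^t\Lambda^\vee)\otimes\O[\cX]$. We claim that every nonzero element of $V_k^{\fS_k}$ is the leading coefficient of a homogeneous polynomial section with leading exponent $k$.

Functions of $\Phi$ and Pl\"ucker coordinates do not involve $x$. The matrix $\wedge^jN$ has leading term
\[x_1\cdots x_j\cdot h(e_1\wedge\dots\wedge e_j)\otimes h(f_1^\vee\wedge\dots\wedge f_j^\vee).\]
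Take products of $m$ Pl\"ucker coordinates with $k_j-k_{j+1}$ minors of $N$ of size $j$ for each $j$, where $k_{t+1}=0$. Their leading coefficients span $H^0(H/B,L_{\mu(k)})$, because multiplication of sections of dominant line bundles is surjective \cite[Theorem 3.1.2]{BK}. The claim now follows from Lemma \ref{inv}.

Let $s\in H^0(\widetilde\cZ,\cL^m)$ be homogeneous. By Lemma \ref{extend} and the claim, we can subtract a polynomial section so as to increase its leading exponent. There are finitely many exponents of a given degree, so $s$ is polynomial.

Thus $\widetilde\cZ$ and $\cZ$ have the same sections of $\cL^m$ for all $m$. As $\cL$ is relatively ample, $\widetilde\cZ=\cZ$. The case $m=0$ shows that $\cX$ is normal.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}(c)]
Take $m=0$. We have just shown that the ring of leading terms of $\O[\cX]$ is
\[\mathcal R=\bigoplus_kV_k^{\fS_k}x^k,\]
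and that it is finitely generated. It is obtained from $\O[\cX]$ by passing $t$ times to an associated graded ring, for filtrations that are finite in each degree. So it suffices to show that $\mathcal R$ is Cohen--Macaulay.

For $J\subseteq\{1,\dots,t-1\}$ let $\mathcal R_J=\bigoplus V_kx^k$, summed over the partitions with $k_i=k_{i+1}$ for all $i\in J$. This is the ring of functions on the total space $\mathcal T$ of a sum of $t-|J|$ antidominant line bundles on $Y$. As $Y\to H$ is proper and generically finite, $\mathcal T$ is proper and birational over $\Spec\mathcal R_J$.

The canonical bundle of $Y$ is trivial. So $\O_{\mathcal T}$ and $\omega_{\mathcal T}$ both push forward to sums of dominant line bundles on $Y$. These have no higher cohomology. Indeed, $Y$ is a principal open subset of a vector bundle on $H/B$ which is an extension of a trivial bundle by the cotangent bundle, and the vanishing for the cotangent bundle is \cite[Theorem 2]{KLT}. By Kempf's criterion, $\mathcal R_J$ is Cohen--Macaulay of relative dimension $n^2-|J|$.

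Each $\mathcal R_J$ is a quotient ring of $\mathcal R_\varnothing$, and so is finite over $\mathcal R$ by Lemma \ref{inv}. Let $\fS_J$ be generated by the transpositions $(i,i+1)$ with $i\in J$. It acts $\mathcal R$-linearly on $\mathcal R_J$. The natural projections, with the usual signs, give a complex
\[0\to\mathcal R\to\mathcal C^0\to\dots\to\mathcal C^{t-1}\to0,\qquad\mathcal C^p=\bigoplus_{|J|=p}(\mathcal R_J\otimes\sgn)_{\fS_J}.\]
The $x^k$-part of $\mathcal C^\bullet$ is the tensor product over $\fS_k$ of $V_k\otimes\sgn$ with the augmented chain complex of the Coxeter complex of $\fS_k$. That Coxeter complex is a sphere whose reduced homology is $\sgn$. Since $\ell\nmid|\fS_k|$, our complex is exact.

Finally, $\mathcal C^p$ is a sum of direct summands of the $\mathcal R_J$, so it is zero or Cohen--Macaulay of codimension $p$. The depth lemma shows that $\mathcal R$ is Cohen--Macaulay.
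\end{proof}

\subsection{Class groups of completed rings}

Let $\cZ_\Sigma\to\cX_\Sigma$ be the product over $\O$ of the local models for $v\in\Sigma$. Both schemes are flat, with normal generic fiber and reduced special fiber, so they are normal. The map is small, and $\cX_\Sigma$ is Cohen--Macaulay. By excellence $\Spec R_\infty\to\cX_\Sigma$ is a regular morphism. Hence $R_\infty$ is a normal Cohen--Macaulay domain, and the base change $\cZ_\infty\to\Spec R_\infty$ is small with normal source.

Let $j$ be the inclusion of the smooth locus of $\cZ_\Sigma$, and let $\mathcal U\subset\cZ_\infty$ be the preimage of that locus. It is regular and has complement of codimension at least two. So $\Cl(R_\infty)=\operatorname{Pic}(\mathcal U)$.

\begin{lemma}\label{pure}
We have $R^1j_*\mu_2=0$.
\end{lemma}

\begin{proof}
The hermitian and orthogonal factors of $\cZ_\Sigma$ are smooth. By Lemma \ref{slice} and smooth base change, it suffices to treat $C=\prod C_{s_v}$ at a point $y$ of the zero section $i:\Xi=\prod\Xi_{s_v}\to C$.

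Scaling $N$ contracts $C$ onto $\Xi$ along the projection $p:C\to\Xi$, and $Rj_*\mu_2$ is equivariant for this action. The contraction lemma says that $i^*\mathcal K\cong Rp_*\mathcal K$ for such complexes $\mathcal K$; over a general base it is a special case of the hyperbolic localization theorem of \cite{Ric}. So the stalk at $y$ is
\[H^1(C^{\rm sm}\times_\Xi\Xi_y,\mu_2),\]
where $\Xi_y$ is the strict henselization. This group injects into the $H^1$ of any dense open subset. Take the preimage of the cyclic locus $\Xi_y^{\rm cyc}$, which is a vector bundle over $\Xi_y^{\rm cyc}$ by Section \ref{ss:model}.

The scheme $\Xi_y$ is a complete intersection that is regular in codimension $2$, and the complement of $\Xi_y^{\rm cyc}$ has codimension at least $2$. By Grothendieck's purity theorem \cite[X, 3.4]{SGA2}, $H^1(\Xi_y^{\rm cyc},\mu_2)=H^1(\Xi_y,\mu_2)=0$.
\end{proof}

\begin{lemma}\label{fiber}
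The geometric closed fiber of $\cZ_\infty$ is connected and has $H^1(-,\mu_2)=0$.
\end{lemma}

\begin{proof}
It is connected by Zariski's main theorem, and it is a product of local fibers. At a hermitian or orthogonal place the fiber is a point if $\Nb\ne0$, and the projective space of $\ker(\Pb-\lambda)$ if $\Nb=0$.

At a quaternionic place put $\mathcal H=\ker\Nb/\im\Nb$. By Lemma \ref{slice}, the fiber consists of the $\Pb$-stable subspaces $W'\subset\mathcal H$ of half the dimension such that $\Pb$ has eigenvalues $a_i$ on $\mathcal H/W'$ and $qa_i$ on $W'$, for some multiset $\{a_i\}$. This multiset is determined by the identities
\[\operatorname{tr}(\Pb^j|\mathcal H)=(1+q^j)\sum_ia_i^j\qquad(1\le j\le t).\]
So the fiber is the product, over the generalized eigenspaces $\mathcal H_\alpha$, of the varieties of $\Pb$-stable $r_\alpha$-dimensional subspaces of $\mathcal H_\alpha$. These have pavings by affine spaces \cite{Shi}. Hence so does the whole closed fiber, and its odd cohomology vanishes.
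\end{proof}

\begin{proof}[Proof of Theorem \ref{selfdual}]
The formation of $R^1j_*\mu_2$ commutes with regular base change, by Popescu's theorem and smooth base change. Lemma \ref{pure}, proper base change and Lemma \ref{fiber} therefore give
\[H^1(\mathcal U,\mu_2)=H^1(\cZ_\infty,\mu_2)=H^1(\Spec R_\infty,\mu_2).\]
By the Kummer sequence, every line bundle of order dividing $2$ on $\mathcal U$ comes from the local ring $R_\infty$, and so is trivial. Thus $\Cl(R_\infty)$ has no $2$-torsion.

The transpose of $\wedge^{t_v}N$ factors through $\wedge^{t_v}\Lambda^\vee\to\cL$, and the two maps have the same kernel on $\cZ^\circ$. So Proposition \ref{local}(b) identifies $H^0(\cZ,\cL)$ with the row module of $\wedge^{t_v}N$. By flat base change, $A_\infty$ is the module of sections of $\boxtimes_v\cL$ on $\cZ_\infty$.

Since $\cZ_\infty\to\Spec R_\infty$ is small, $A_\infty$ is reflexive. By Proposition \ref{local}(a), $\omega_{R_\infty}$ is the module of sections of $\boxtimes_v\cL^2$, so $2[A_\infty]=[\omega_{R_\infty}]$. Part (b) with $m=2$ shows that $A_\infty\otimes A_\infty\to\omega_{R_\infty}$ is surjective. A module $M_\infty$ as in the theorem also satisfies $2[M_\infty]=[\omega_{R_\infty}]$, and hence $M_\infty\cong A_\infty$.
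\end{proof}

\subsection{Counting generators}

\begin{prop}\label{count}
The numbers $m_v$ satisfy (a) and (b) of Theorem \ref{main}.
\end{prop}

\begin{proof}
As $A_v$ is a quotient of $\wedge^{t_v}\Lambda^\vee\otimes R_v$, the dual of $A_v\otimes\F$ is a subspace $\mathcal E\subseteq\wedge^{t_v}\F^n$. It contains $\det W$ for every $\F$-point $W$ of the closed fiber. On the other hand, if a linear form with coefficients in $R_v$ vanishes on $\det W$ over $\cZ\times_\cX\Spec R_v$, then its reduction vanishes on $\mathcal E$.

At a hermitian or orthogonal place, vectors $x\in W$ satisfy $(\Phi-\lambda)x=0$ and $x\wedge Ny=0$ for all $y$. So $\mathcal E$ is $\im\Nb$ if $\Nb\ne0$, and $\ker(\Pb-\lambda)$ otherwise.

At a quaternionic place, $\det W$ is killed by exterior multiplication by $Ny$ for $y\in\Lambda$, and by contraction with $\psi\circ N$ for $\psi\in\Lambda^\vee$. Hence $\mathcal E\subseteq\det(\im\Nb)\otimes\wedge^s\mathcal H$, where $\dim\mathcal H=2s$. By Hensel's lemma $R_v^n$ decomposes according to the eigenvalues of $\Pb$. So does $W$, and its summands have constant rank because the closed fiber is connected. It follows that
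\[\mathcal E\subseteq\det(\im\Nb)\otimes\bigotimes_\alpha\wedge^{r_\alpha}\mathcal H_\alpha.\]
If $\Pb$ is semisimple on $\mathcal H$, then every choice of $r_\alpha$-dimensional subspaces of the $\mathcal H_\alpha$ gives a point of the closed fiber. So equality holds.
\end{proof}

\section{The construction of $M_\infty$}

\subsection{Spaces of automorphic forms}

Let $Q$ be empty or one of the sets of Lemma \ref{TW}. For $v\in Q$ the group $G_{F_v}$ is split. Choose a split maximal torus $T_v$ and an Iwahori subgroup $I_v\subset K_v$ in good position. Let $\Delta_v$ be the maximal $\ell$-power quotient of the group of points of $T_v$ over the residue field, and let $I_v^1$ be the kernel of $I_v\to\Delta_v$. Replacing $K_v$ by $I_v$, respectively $I_v^1$, for $v\in Q$ defines levels $K_0(Q)$ and $K_1(Q)$. Put $\Delta_Q=\prod_v\Delta_v$.

The double coset operators $[\tau]=[I_v^1\tau I_v^1]$, for $\tau\in T_v(F_v)$ dominant, commute and are invertible \cite{Vig}. They extend to an action of $T_v(F_v)$. A diagonalization of $\bar r(\mathrm{Frob}_v)$ gives an unramified character $\bar\chi_v$ of this group. Let $M_Q$ be the localization of $\mathcal S(K_1(Q))_\m$ at the characters $\bar\chi_v$. It is an $R_Q$-module by Lemma \ref{RtoT}.

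Every lift of $\bar r|_{G_{F_v}}$ is conjugate into the dual torus. Local class field theory therefore gives a map $\O[\Delta_Q]\to R_Q$, and $R_Q\otimes_{\O[\Delta_Q]}\O=R$. The next lemma is standard; compare \cite[\S7]{BHKT}.

\begin{lemma}\label{free}
Via this map, $M_Q$ is a free $\O[\Delta_Q]$-module with $M_Q\otimes_{\O[\Delta_Q]}\O\cong M$.
\end{lemma}

\begin{proof}
Let $\chi_v$ be a character lifting $\bar\chi_v$ that occurs in $M_Q[1/\ell]$. Since $q_v\equiv1\pmod\ell$ and the residual eigenvalues are distinct, $\chi_v$ is regular and $\chi_v\circ\alpha^\vee$ is not an integral power of $|\cdot|$ for any root $\alpha$. So the corresponding principal series is irreducible and equals $\pi_v$. Proposition \ref{aut} then shows that $\Delta_Q$ acts through $R_Q$ as it does by translation.

No element of $G(F)$ has order $\ell$, because $[E(\zeta_\ell):E]=\ell-1>n+1$. So $\mathcal S(K_1(Q))$ is free over $\O[\Delta_Q]$, with coinvariants $\mathcal S(K_0(Q))$.

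Modulo $\varpi$, the Iwahori--Hecke algebra at $v$ is the group algebra of $X_*(T_v)\rtimes W_G$, where the Weyl group $W_G$ has order prime to $\ell$. The $K_v$-invariants are the $W_G$-invariants, and after localizing at $\m$ they are supported on the orbit of $\bar\chi_v$. The group $W_G$ acts simply transitively on this orbit. So projection from $M$ to the $\bar\chi$-part of $\mathcal S(K_0(Q))_\m$ is an isomorphism modulo $\varpi$, and hence an isomorphism.
\end{proof}

\begin{lemma}\label{dual}
There is an isomorphism of $R_Q$-modules $M_Q\cong\Hom_\O(M_Q,\O)$.
\end{lemma}

\begin{proof}
We first define an automorphism $\theta$ of $G(\A_{F,f})$ that preserves $K_1(Q)$. In case (O) it is the identity.

In case (U), start from the automorphism $\theta_0=1\otimes c$ of $G$. At a split place it is $g\mapsto(g^\dagger)^{-1}$. At an inert place $\cB$ is split, so $\theta_0$ is induced by a conjugate-linear map that conjugates the hermitian form up to sign. In both cases $\theta_0(K_v)$ is conjugate to $K_v$ in $G(F_v)$. Choose $h\in G(\A_{F,f})$ such that $\theta(g)=h^{-1}\theta_0(g)h$ preserves $K$ and is the pinned outer automorphism at the places of $Q$ and those above $\ell$.

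By (2) the weight lies in the lowest alcove, so Weyl modules and dual Weyl modules agree. Hence $\cW\circ\theta\cong\cW^\vee$. The map $f\mapsto f(\theta_0(\cdot)h)$, which is the identity in case (O), thus identifies $\mathcal S(K_1(Q))$ with the space of forms of coefficient module $\cW^\vee$. The stabilizers have order prime to $\ell$, so integration gives a perfect pairing on $\mathcal S(K_1(Q))$. The adjoint of the double coset operator $[g]$ is $[\theta(g)^{-1}]$. In particular the spherical operators are self-adjoint, and so is the action of $R_Q$.

For $v\in Q$ and $\tau\in T_v(F_v)$ we have $\theta(\tau)^{-1}=w_0\tau w_0^{-1}$, where $w_0$ represents the longest Weyl element. For dominant $\tau$, lengths add in one of the products $w_0\tau$ and $\tau w_0^{-1}$, the same one for all such $\tau$. The braid relations \cite{Vig} therefore give a unit $a_v$ of the Hecke algebra of $I_v^1$ with $[w_0\tau w_0^{-1}]=a_v[\tau]a_v^{-1}$ for all dominant $\tau$.

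Apply $\prod a_v$ to the second variable of the pairing. The new pairing is perfect, and the operators $[\tau]$ are now self-adjoint as well. It restricts to a perfect pairing on $M_Q$.
\end{proof}

\subsection{Patching and the properties of $M_\infty$}

Let $S_\infty$ be a power series ring over $\O$ in $d_0r+|S|\dim\Gh$ variables, with augmentation ideal $\n$. Then $\dim S_\infty=\dim R_\infty$. Let $S_i$ be the quotient of $S_\infty$ given by $\O[\Delta_{Q_i}]$ with the framing variables adjoined.

The module $M_{Q_i}\otimes_{R_{Q_i}}R_{Q_i}^\square$ is free over $S_i$ by Lemma \ref{free}. Since $\Hom_\O(-,\O)\cong\Hom_{\O[\Delta_{Q_i}]}(-,\O[\Delta_{Q_i}])$, Lemma \ref{dual} gives it a perfect $S_i$-valued pairing for which $R_\infty$ is self-adjoint.

We patch as in \cite[(3.3.1)]{Kis}, and include the reductions of these pairings in the patching data; compare \cite[\S4]{M1}. There are still finitely many data at each finite level. We obtain a map $S_\infty\to R_\infty$, a surjection $R_\infty/\n\to R$, and an $R_\infty$-module $M_\infty$ that is finite free over $S_\infty$, with
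\[M_\infty/\n\cong M,\qquad M_\infty\cong\Hom_{S_\infty}(M_\infty,S_\infty)\]
as $R_\infty$-modules.

\begin{prop}\label{patched}
We have $M_\infty\cong A_\infty$.
\end{prop}

\begin{proof}
The module $M_\infty$ is maximal Cohen--Macaulay over the normal domain $R_\infty$. So it is faithful and reflexive, and $R_\infty$ is finite over $S_\infty$. Then $\omega_{R_\infty}=\Hom_{S_\infty}(R_\infty,S_\infty)$, which gives $M_\infty\cong\Hom_{R_\infty}(M_\infty,\omega_{R_\infty})$.

Let $\mathfrak p$ be the prime of $R_\infty$ given by an eigenform in $M$. By Lemma \ref{points} it lies over $\prod_v\cZ^\circ$, so $R_\infty$ is regular at $\mathfrak p$ and $M_\infty$ is free there. The same lemma shows that the fiber at $\mathfrak p$ has dimension one. Hence $M_\infty$ has generic rank one, and Theorem \ref{selfdual} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have $M/\m M=A_\infty\otimes\F=\bigotimes_v(A_v\otimes\F)$. Together with Proposition \ref{count}, this gives the multiplicity formula.

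Also, $M\cong A_\infty/\n$ is an $\O$-torsion free quotient of the free $\T$-module $\bigotimes_v\wedge^{t_v}(\T^n)^\vee$. The row module of $\bigotimes_v\wedge^{t_v}N_v$ is another such quotient. Every point of $\Spec\T[1/\ell]$ lies over $\prod_v\cZ^\circ$, and there both quotients are the dual of the line $\bigotimes_v\det(\im N_v)$. So they agree after inverting $\ell$, and are therefore equal.
\end{proof}

\subsection{Endomorphisms of Hecke modules}

\begin{proof}[Proof of Theorem \ref{RT}]
As $R_\infty$ is Cohen--Macaulay, it is free over $S_\infty$. So $R_0=R_\infty/\n$ is finite free over $\O$, and $\omega_{R_\infty}/\n=\Hom_\O(R_0,\O)$. Reducing the surjection of Theorem \ref{selfdual} modulo $\n$ gives a surjection
\[M\otimes_{R_0}M\to\Hom_\O(R_0,\O).\]
The target is a faithful $R_0$-module, so $M$ is faithful too. Hence the surjections $R_0\to R\to\T$ are isomorphisms.

By Lemma \ref{points}, a $\T$-endomorphism of $M$ is multiplication by an element of $\T[1/\ell]$. By the surjection above, this element preserves the lattice $\Hom_\O(\T,\O)$. It therefore preserves the dual lattice $\T$, and so lies in $\T$.

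Finally, $\T$ is Gorenstein if and only if $R_\infty$ is, that is, if and only if $2[A_\infty]=0$. The class group has no $2$-torsion, so this holds exactly when $A_\infty$ is free. That is the case of multiplicity one.
\end{proof}

\end{document}
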